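\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{theorem-non}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\khr}{\widetilde{Kh}}

\title{A twist formula and the exact width for the Khovanov homology of torus links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
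Let $L_k$ be obtained from a link by inserting $k$ full twists on $p$ strands. We prove that the integral Khovanov homologies of the $L_k$ together form a finitely generated module over a polynomial ring in $\lfloor p/2\rfloor+1$ variables. It follows that for large $k$ their Poincar\'e polynomials are given by a closed formula of the same shape as the one for their Jones polynomials, and that their torsion has bounded exponent. This applies to torus links on any number of strands. We also determine the homological width of every torus link, over every field.
\end{abstract}

\maketitle

\section*{Introduction}

The Jones polynomial of a torus link has a closed form because the full twist on $p$ strands acts on the Temperley--Lieb algebra with only $\lfloor p/2\rfloor+1$ eigenvalues. For the same reason there is a closed form for any family of links obtained by repeated twisting. Benheddi \cite{Be} asked whether such formulas have counterparts in Khovanov homology \cite{Kh}. We study the following version of his question.

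\medskip
\emph{Is the Khovanov homology of an infinite twist family, such as the torus links on $p$ strands, described by finitely many data, as its Jones polynomial is?}
\medskip

For the negative torus links $T_{p,q}$ this has been approached by direct computation, for $p=2$ by Khovanov \cite{Kh}, for $p=3$ by Turner \cite{Tu} and Sto\v{s}i\'c \cite{St2}, and for $p=4$ by Kelom\"aki \cite{Ke}. Formulas in terms of eigenvalues, known as evolution formulas, were found experimentally by Anokhina and Morozov \cite{AM} and proved for a family of alternating knots in \cite{DPP}. For general $p$, attention has centred on the stable limit $q\to\infty$ of Sto\v{s}i\'c \cite{St1}. That limit is an algebra \cite{Ho,Be} and is the subject of a conjecture of Gorsky, Oblomkov and Rasmussen \cite{GOR,BGHW}, but it accounts for only one of the eigenvalues.

We show that there is a stable limit for each eigenvalue, and that together these limits determine the homology after any sufficiently large number of twists. Choose $p$ parallel strands in a diagram of an oriented link $L$, of which $p'$ point downwards. Let $L_k$ be the result of inserting the braid $(\sigma_1\cdots\sigma_{p-1})^{-pk}$ there. Over a field we write $P(L)=\sum \dim Kh^{i,j}(L)\,t^iv^j$, and we record bi-degrees as monomials in $t$ and $v$. Put $h=\lfloor p/2\rfloor$ and
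\[
\lambda_r=(tv^3)^{2p'(p-p')}\;t^{-2r(p-r)}\,v^{-p(p-1)-2r(p-r+1)},\qquad 0\le r\le h .
\]

\begin{mainthm}
Let $R$ be $\Z$ or a field.
\begin{enumerate}[(i)]
\item There are commuting maps $\alpha_r\colon Kh(L_k;R)\to Kh(L_{k+1};R)$ of bi-degree $\lambda_r$ which make $\bigoplus_{k\ge0}Kh(L_k;R)$ a finitely generated $R[\alpha_0,\dots,\alpha_h]$-module.
\item Over a field, the Poincar\'e series of the direct limit of the $Kh(L_k)$ along $\alpha_r$ is the expansion of a rational function $A_r(t,v)$, and for all sufficiently large $k$
\[
P(L_k)=A_0\lambda_0^k+A_1\lambda_1^k+\dots+A_h\lambda_h^k .
\]
The total dimension of $Kh(L_k)$ is eventually a polynomial in $k$ of degree at most $h$.
\item A single positive integer annihilates the torsion of $Kh(L_k;\Z)$ for all $k$. For each prime power, the polynomial counting the cyclic summands of that order also has the form $\sum_r B_r(t,v)\lambda_r^k$ for large $k$.
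\end{enumerate}
The same statements hold for reduced Khovanov homology.
\end{mainthm}

In particular, for every $p$ the integral Khovanov homology of all the links $T_{p,q}$ is encoded by finitely many rational functions and finitely many initial cases. We prove the theorem for several twist sites at once. We do not compute the functions $A_r$, nor the value of $k$ from which the formula holds.

The proof follows the plan of categorical diagonalization, due to Elias and Hogancamp \cite{EH}, who carried it out for Soergel bimodules in characteristic zero. The idea of treating all powers of the full twist as one graded ring is due to Gorsky, Negu\c{t} and Rasmussen \cite{GNR}. We construct the required eigenmaps for Khovanov homology over $\Z$, starting from a computation of Ren \cite{Re}.

Our second result is explicit and holds for all $p$ and $q$. Cut a $p\times q$ rectangle into squares by the Euclidean algorithm, removing a largest possible square at each step, and let $m_1,m_2,\dots$ be the sides of the squares.

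\begin{theorem-non}[Theorem \ref{width}]
For all $p,q\geq 1$ and over every field, the reduced Khovanov homology of $T_{p,q}$ has width
\[
w\bigl(\khr(T_{p,q})\bigr)=1+\sum_{k}\left\lfloor \frac{(m_k-1)^2}{4}\right\rfloor .
\]
\end{theorem-non}

For instance, the squares for $T_{8,13}$ have sides $8,5,3,2,1,1$, so the width is $18$. The theorem shows that the lower bounds of Sto\v{s}i\'c for $T_{2n,2nk}$ \cite{St2} and of Benheddi for $T_{4,q}$ \cite{Be} are sharp. The lower bound comes from knot Floer homology, whose width was computed for several families of torus knots in \cite{JLPZ}. The main point is the upper bound. For $T_{n,n}$ and $T_{n,n+1}$ it is contained in \cite{Re}, and bounds for general positive braids are given in \cite{BFLZ}.

\subsection*{Outline of the paper}
Section 1 collects what we need about tangles, exact sequences and cables. In Section 2 we construct the maps $\alpha_r$. In Section 3 we prove the Main Theorem. In Section 4 we compute the width, and compare our results with the Gorsky--Oblomkov--Rasmussen conjecture. Section 5 contains the proofs of two lemmas used earlier.

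\section{Khovanov homology of tangles}

\subsection{Background}
We write $[i,j]$ for the shift that raises the homological degree by $i$ and the quantum degree by $j$, and we put $\delta=j-2i$. The \emph{width} of a bi-graded space is $w=\frac12(\delta_{\max}-\delta_{\min})+1$. Over a field, taking the mirror image dualizes Khovanov homology and negates both degrees.

We use Bar-Natan's category of dotted cobordisms over $\Z$ \cite{BN}. Let $\K(m,n)$ be the homotopy category of bounded complexes of shifted crossingless tangles with $m$ upper and $n$ lower endpoints. An oriented tangle has a complex in $\K(m,n)$, which is an isotopy invariant. We write $YZ$ for $Y$ stacked on top of $Z$, and use the same notation for morphisms, keeping $\circ$ for their composition. Stacking is exact in each variable. The trivial braid $\one=\one_n$ is its unit, and the complexes of braids are invertible.

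Put $\Hom^{g}(Y,Z)=\Hom(Y[g],Z)$ for $g\in\Z^2$. These groups are the homology of a finitely generated free complex, and $\Hom^g(Y,Z;\F)$ denotes its homology with coefficients in a field $\F$. Let $c=c_i\in\K(n,n-2)$ be the cup joining the upper endpoints $i$ and $i+1$, and let $e_i\in\K(n,n)$ be the corresponding Temperley--Lieb generator. The following facts are standard. They hold because the morphisms between two crossingless tangles are given by the Khovanov homology of their union.
\begin{enumerate}[(K1)]
\item If $\widehat Y$ is the closure of $Y\in\K(n,n)$, then $\Hom^{i,j}(\one,Y)=H^{i,j+n}(\widehat Y)$.
\item $\Hom^*(cY,cZ)=\Hom^*(Y,Z)\otimes\Z[x]/(x^2)$, where $x$ is a dot on the cup, of degree $(0,-2)$.
\item With any coefficients, there is an isomorphism $\Hom^g(c_i,Yc_i)\cong\Hom^g(e_i[0,-1],Y)$. For $\alpha\in\Hom^g(\one,Y)$, it takes $\alpha c_i$ to the composite of $\alpha$ with the saddle $e_i[0,-1]\to\one$.
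\item Non-zero morphisms between crossingless tangles without circles have quantum degree at most $0$.
\end{enumerate}

Let $N_i$ be the cone of the saddle $e_i[0,-1]\to\one$. It is the complex of $\sigma_i^{-1}$, shifted so that the term $\one$ lies in degree $(0,0)$. The \emph{full twist} is
\[
F=F_n=(N_1\cdots N_{n-1})^n,
\]
with $F_n=\one$ for $n\le1$. If $n'$ of the strands point downwards, the twist has $n_+=2n'(n-n')$ positive crossings, and its complex with the usual normalization is
\begin{equation}\label{norm}
F_n[\,n_+,\;3n_+-n(n-1)\,].
\end{equation}
A cup can be pulled through a full twist. Applying \eqref{norm} with $n'=1$ on one side of this isotopy and $n'=0$ on the other gives an equivalence
\begin{equation}\label{pull}
\varphi\colon F_n\,c\ \xrightarrow{\ \simeq\ }\ c\,F_{n-2}[-2(n-1),-2n].
\end{equation}

\subsection{Skein inequalities}
Let $L_+,L_-,L_0$ be an oriented skein triple in which the two strands of $L_0$ lie on different components. Let $C$ be one of these components and put $\ell=\operatorname{lk}(C,L_0\setminus C)$. Let $L_\infty$ be the unoriented smoothing, oriented by reversing the part that comes from $C$. Its diagram has $2\ell$ more negative crossings than that of $L_0$. The long exact sequences of the two crossings therefore give, over any field, the coefficientwise inequalities
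\begin{align}
P(L_+)&\le v\,P(L_0)+t^{2\ell+1}v^{6\ell+2}P(L_\infty),\label{s1}\\
P(L_0)&\le v^{-1}P(L_+)+t^{2\ell}v^{6\ell+1}P(L_\infty),\label{s2}\\
P(L_0)&\le v\,P(L_-)+t^{2\ell}v^{6\ell-1}P(L_\infty).\label{s3}
\end{align}

We shall apply them to cables. Fix coprime integers $a,b\ge1$, and frame the \emph{positive} $(a,b)$ torus knot by the torus on which it lies. For $0\le e\le d-1$, let $X_{d,\pm e}$ be its satellite with pattern the closed $d$-strand braid $\sigma_1^{\pm1}\cdots\sigma_e^{\pm1}$. Thus $X_{d,0}$ is the mirror image of $T_{da,db}$. Let $X_{0,0}$ be the empty link, and let $U$ be the unknot.

\begin{lemma}\label{cable}
Let $0\le e\le d-2$. At the last crossing of the pattern of $L_\pm=X_{d,\pm(e+1)}$ we have
\[
L_0=X_{d,\pm e},\qquad \ell=(d-1)ab,\qquad
L_\infty=\begin{cases}X_{d-2,\pm(e-1)}&\text{if }e\ge1,\\ X_{d-2,0}\sqcup U&\text{if }e=0.\end{cases}
\]
\end{lemma}

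\begin{proof}
Take for $C$ the strand $e+2$. It is a parallel copy of the companion, and the framing is $ab$, which gives $\ell$. In $L_\infty$, slide the cup once around the companion. If $e=0$, it meets the cap and forms a split unknot. If $e\ge1$, it turns the crossing $\sigma_e^{\pm1}$ into a kink, which can be removed.
\end{proof}

\section{The eigenmaps of the full twist}

For $0\le r\le n/2$ put
\[
g_{n,r}=\bigl(-2r(n-r),\,-2r(n-r+1)\bigr).
\]
The shift in \eqref{pull} is $g_{n,1}$, and $g_{n,r}=g_{n,1}+g_{n-2,r-1}$ for $r\ge1$. We prove the following lemma in Section 5.

\begin{lemma}\label{degree}
Let $g=g_{n,r}$.
\begin{enumerate}[(i)]
\item $\Hom^{g}(\one,F_n)\cong\Z$ and $\Hom^{g+(0,2)}(\one,F_n)=0$.
\item If $r\ge1$, then $\Hom^{g}(N_i,F_n;\F)=0$ for every $i$ and every field $\F$.
\end{enumerate}
\end{lemma}

\begin{definition}
The \emph{eigenmap} $\alpha_r=\alpha_{n,r}$ is a generator of $\Hom^{g_{n,r}}(\one,F_n)$. For $r=0$ we take the inclusion of the term $\one$ of $F_n$. We write $Q_r=Q_{n,r}$ for the cone of $\alpha_r$.
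\end{definition}

The inclusion does generate, since every chain map $\one\to F_n$ of degree $(0,0)$ is a multiple of it. The next statement is a version for tangles of the saddle isomorphism in \cite[Theorem 2.1]{Re}.

\begin{proposition}\label{cup}
For $r\ge1$ and every cup $c$ we have $\varphi\circ(\alpha_{n,r}\,c)=\pm\, c\,\alpha_{n-2,r-1}$. Consequently $Q_{n,r}\,c\simeq c\,Q_{n-2,r-1}[g_{n,1}]$.
\end{proposition}

\begin{proof}
Put $g=g_{n,r}$ and $g'=g_{n-2,r-1}$. By \eqref{pull} and (K2),
\[
\Hom^{g}(c,F_nc)\cong\Hom^{g'}(\one,F_{n-2})\oplus x\cdot\Hom^{g'+(0,2)}(\one,F_{n-2}).
\]
By Lemma \ref{degree}(i), this group is infinite cyclic and is generated by $c\,\alpha_{n-2,r-1}$. So $\varphi\circ(\alpha_{n,r}c)=m\cdot c\,\alpha_{n-2,r-1}$ for some integer $m$.

Let $c=c_i$. By (K3), the triangle $e_i[0,-1]\to\one\to N_i$ gives an exact sequence
\[
\Hom^g(N_i,F_n;\F)\longrightarrow\Hom^g(\one,F_n;\F)\xrightarrow{\ \alpha\mapsto\alpha c\ }\Hom^g(c,F_nc;\F).
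\]
The second map is injective by Lemma \ref{degree}(ii). The reduction of $\alpha_{n,r}$ modulo any prime is non-zero, by the universal coefficient theorem. Hence no prime divides $m$.
\end{proof}

We can now prove an integral form of the Cayley--Hamilton relation for the full twist.

\begin{theorem}\label{CH}
For $h=\lfloor n/2\rfloor$, the complex $Q_hQ_{h-1}\cdots Q_0$ is contractible.
\end{theorem}

\begin{proof}
Let $\mathcal T_s\subset\K(n,n)$ be the triangulated subcategory generated by the shifts of crossingless tangles with at most $s$ through strands. Then $\mathcal T_n=\K(n,n)$ and $\mathcal T_{n-2h-2}=0$. It suffices to show that $Q_r\mathcal T_{n-2r}\subset\mathcal T_{n-2r-2}$, and by exactness we may check this on generators.

A crossingless tangle with at most $n-2r$ through strands has the form $c_{i_1}\cdots c_{i_r}Z$ with $Z$ crossingless. Applying Proposition \ref{cup} $r$ times gives, up to a shift,
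\[
Q_{n,r}\,c_{i_1}\cdots c_{i_r}Z\simeq c_{i_1}\cdots c_{i_r}\,Q_{n-2r,0}\,Z .
\]
The complex $Q_{n-2r,0}$ is equivalent to $F_{n-2r}$ with its term $\one$ deleted. Each remaining term has at most $n-2r-2$ through strands, and stacking does not increase this number.
\end{proof}

The eigenmaps have even homological degree, so no signs occur when they are stacked.

\begin{proposition}\label{commute}
We have $\alpha_rF=F\alpha_r$ as morphisms $F\to FF$, and $\alpha_r\alpha_s=\alpha_s\alpha_r$ as morphisms $\one\to FF$.
\end{proposition}

\begin{proof}
Since $F$ is invertible, $\alpha_rF$ and $F\alpha_r$ both generate $\Hom^{g_{n,r}}(F,FF)\cong\Z$. So $\alpha_rF=\pm F\alpha_r$. Composing either of them with $\alpha_r$ gives $\alpha_r\alpha_r$. Thus the sign is $+$ provided $2\alpha_r\alpha_r\ne0$.

Let $Z\in\K(n,n-2r)$ be a stack of $r$ cups, and put $F'=F_{n-2r}$. Suppressing shifts, Proposition \ref{cup} gives an equivalence $\psi\colon FZ\to ZF'$ with $\psi\circ(\alpha_rZ)=Z\alpha_0$. Then
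\[
(\psi F')\circ(F\psi)\circ(\alpha_r\alpha_rZ)=Z\alpha_0\alpha_0 ,
\]
which is the inclusion of the term $Z$ of $ZF'F'$. The terms of this complex in homological degree $-1$ have the form $Ze_i[0,-1]$. By (K4) there is no non-zero degree-preserving map from $Z$ to any of them. So no non-zero multiple of the inclusion is null-homotopic, and $2\alpha_r\alpha_r\neq0$.

Finally, $\alpha_r\alpha_s=(\alpha_rF)\circ\alpha_s=(F\alpha_r)\circ\alpha_s=\alpha_s\alpha_r$.
\end{proof}

\section{The modules of twist families}

\subsection{Finite generation}
Let $D$ be a link diagram with $m$ disjoint empty boxes, the $i$th of which has $p_i$ upper and $p_i$ lower endpoints. More generally, $D$ may be a bounded complex of crossingless diagrams with such boxes. Given $Y_i\in\K(p_i,p_i)$, let $H(Y_1,\dots,Y_m)$ be the Khovanov homology, with coefficients in $R$, of the complex obtained by filling the boxes. For the reduced theory we put a basepoint outside the boxes, and nothing below changes. The functor $H$ takes exact triangles in any one variable to long exact sequences. Define
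\[
M(Y_1,\dots,Y_m)=\bigoplus_{k_1,\dots,k_m\ge0}H(F^{k_1}Y_1,\dots,F^{k_m}Y_m).
\]
Let $\alpha^{(i)}_r$ be the operator induced by $\alpha_rF^{k_i}Y_i\colon F^{k_i}Y_i\to F^{k_i+1}Y_i$. Operators in different boxes commute, and operators in the same box commute by Proposition \ref{commute}. So $M(Y_1,\dots,Y_m)$ is a module over the Noetherian ring
\[
S=R\bigl[\alpha^{(i)}_r : 1\le i\le m,\ 0\le r\le p_i/2\bigr],
\]
and morphisms between the $Y_i$ induce $S$-linear maps.

\begin{theorem}\label{fg}
The $S$-module $M(Y_1,\dots,Y_m)$ is finitely generated.
\end{theorem}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Fix $Y_2,\dots,Y_m$, and write $M(Y)=M(Y,Y_2,\dots,Y_m)$ and $\alpha_r=\alpha_r^{(1)}$. We claim that if $M(Q_rY)$ is finitely generated, then so is $M(Y)$.

The triangle $Y[g_{p_1,r}]\to FY\to Q_rY$ gives an exact sequence of $S$-modules
\[
M(Y)\longrightarrow M(FY)\longrightarrow M(Q_rY).
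\]
Here $M(FY)$ is the part of $M(Y)$ with $k_1\ge1$. The first map is induced by $F^{k_1}\alpha_rY$, so by Proposition \ref{commute} it is multiplication by $\alpha_r$. Hence the part of $M(Y)/\alpha_rM(Y)$ with $k_1\ge1$ embeds in $M(Q_rY)$, and is finitely generated. The quotient by this submodule is the part with $k_1=0$. It is the module of a complex with $m-1$ boxes, so it is finitely generated by induction. Thus $M(Y)/\alpha_rM(Y)$ is finitely generated. Homogeneous lifts of its generators generate $M(Y)$, by induction on $k_1$. This proves the claim.

By Theorem \ref{CH} we have $M(Q_h\cdots Q_0Y_1)=0$, where $h=\lfloor p_1/2\rfloor$. The claim lets us remove the factors $Q_h,\dots,Q_0$ one at a time.
\end{proof}

\subsection{The twist formula}
Now let $D$ be an oriented diagram with trivial braids in its boxes. For $\mathbf k=(k_1,\dots,k_m)$, let $L_{\mathbf k}$ be the link with $k_i$ full twists in the $i$th box. Then $M(\one,\dots,\one)=\bigoplus Kh(L_{\mathbf k})$, and we give each summand its usual bi-grading. By \eqref{norm}, the operator $\alpha^{(i)}_r$ then has bi-degree $\lambda^{(i)}_r$, the monomial of the introduction for the $i$th box.

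Let $M=\bigoplus M_{\mathbf k}$ be an $S$-module, graded by $\mathbf k$ and by bi-degree, and let $\mathbf r=(r_1,\dots,r_m)$. The \emph{$\mathbf r$th stable limit} $M_{(\mathbf r)}$ is the direct limit of the $M_{\mathbf k}$ along the maps $\alpha^{(i)}_{r_i}$, with the $M_{\mathbf k}$ for $\mathbf k\ne0$ shifted so that these maps preserve the bi-degree. Equivalently, it is the part with $\mathbf k=0$ of the localization of $M$ at these $m$ variables.

\begin{proposition}\label{formula}
Let $R$ be a field and let $M$ be finitely generated. Then $M_{(\mathbf r)}$ is finite dimensional in each bi-degree, and its Poincar\'e series is the expansion of a rational function $A_{\mathbf r}$. If all the $k_i$ are large enough, the Poincar\'e polynomial of $M_{\mathbf k}$ is equal to
\[
\sum_{\mathbf r}A_{\mathbf r}\prod_{i=1}^m\bigl(\lambda^{(i)}_{r_i}\bigr)^{k_i}.
\]
\end{proposition}

\begin{proof}
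By Hilbert's syzygy theorem, $M$ has a finite resolution by finitely generated free graded modules. Localization is exact, and the statement is invariant under shifts of the gradings. So it suffices to treat $M=S$. This is a tensor product over the boxes, so we may take $m=1$.

Then $S_{(r)}$ is the polynomial ring on the $\alpha_s/\alpha_r$ with $s\ne r$. The points $g_{p,s}$ are the images of the points $(s,s^2)$ under an invertible linear map, so each is a vertex of their convex hull. Hence the degrees $g_{p,s}-g_{p,r}$ of the variables lie in an open half-plane. It follows that $S_{(r)}$ is finite dimensional in each bi-degree, with
\[
A_r=\prod_{s\ne r}\frac1{1-\lambda_s/\lambda_r}.
\]
The Poincar\'e polynomial of $S_k$ is the coefficient of $z^k$ in $\prod_s(1-\lambda_sz)^{-1}$. The partial fraction expansion of this product is $\sum_rA_r(1-\lambda_rz)^{-1}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
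Part (i) is Theorem \ref{fg} for one box. The formula in (ii) is Proposition \ref{formula}. The statement about dimensions is the existence of the Hilbert polynomial for a module over a polynomial ring in $h+1$ variables.

For (iii), put $M=\bigoplus_kKh(L_k;\Z)$. Its torsion subgroup is an $S$-submodule. It is therefore finitely generated, and so is annihilated by some positive integer. For a prime $\pi$, the number of summands $\Z/\pi^a$ in each degree is the dimension in that degree of
\[
\bigl(M[\pi]\cap\pi^{a-1}M\bigr)\big/\bigl(M[\pi]\cap\pi^{a}M\bigr),
\]
where $M[\pi]$ is the kernel of multiplication by $\pi$. This is a finitely generated module over $S/\pi S$, so Proposition \ref{formula} applies to it.
\end{proof}

\begin{example}
Let $L_k=T_{2,2k+1}$. Then $\lambda_0=v^{-2}$ and $x=\lambda_1/\lambda_0=t^{-2}v^{-4}$. Put $\epsilon=1+t^{-1}v^{-2}$. The reduced Poincar\'e polynomial is
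\[
v^{-2k}\bigl(1+\epsilon(x+\dots+x^k)\bigr)=\Bigl(1+\frac{\epsilon x}{1-x}\Bigr)\lambda_0^k+\frac{\epsilon}{1-x^{-1}}\,\lambda_1^k .
\]
The first coefficient is the series of $\khr(T_{2,\infty})$. The second describes the homology as seen from its opposite end, as in Rozansky's construction for links in $S^2\times S^1$ \cite{Ro}.
\end{example}

\begin{remark}
All $h+1$ terms of the formula are needed. For $L_k=T_{p,pk}$, the argument of Proposition \ref{commute} shows that $\alpha_r^k\ne0$ for all $k$, over every field. So every stable limit is non-zero, and hence so is every $A_r$.
\end{remark}

\section{The width of torus links}

\begin{theorem}\label{width}
For all $p,q\ge1$ and over every field, $w(\khr(T_{p,q}))=1+\sum_k\lfloor(m_k-1)^2/4\rfloor$.
\end{theorem}

The width is unchanged by taking mirror images, so we work with the positive torus link $X_{d,0}$, where $d=\gcd(p,q)$, $p=da$ and $q=db$. The sides of the squares satisfy
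\begin{equation}\label{squares}
\sum_km_k^2=pq,\qquad \sum_km_k=p+q-d .
\end{equation}

\subsection{The knots of triangular partitions}
We first enlarge the family of torus knots to one that is closed under suitable crossing changes and smoothings. These knots appear in \cite{GL,CGHM}, and the idea of sweeping a line across the lattice is used for triply graded homology in \cite{Me}.

A \emph{cell} is a pair $(i,j)$ of positive integers. An irrational number $\sigma>0$ orders the cells by the value of $i+\sigma j$. A \emph{triangular partition} is a finite initial segment $\tau$ for one of these orders. If $z=(i,j)$ is the last cell of $\tau$, we call $z$ a \emph{corner} of $\tau$ and put
\[
\tau^z=\{(i',j') : i'+\sigma j'<|i-\sigma j|\}.
\]
This is a smaller initial segment. It is obtained from $\tau$ by deleting the first $2j$ rows if $i>\sigma j$, and the first $2i$ columns otherwise. In either case the other deletion leaves nothing, so $\tau^z$ depends only on $\tau$ and $z$.

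Write the points of $S^3$ as $(e^{2\pi\sqrt{-1}x}\cos\theta,\;e^{2\pi\sqrt{-1}y}\sin\theta)$ with $0\le\theta\le\pi/2$. A piecewise linear path $\theta\mapsto(x,y)$ in the plane then has a \emph{graph} in $S^3$. Let $f_1,f_2$ be two such paths. Suppose that $\gamma=f_1-f_2$ starts on a line $x\in\Z$, ends on a line $y\in\Z$, and avoids $\Z^2$ in between. If an endpoint is a lattice point, we also ask that $\gamma$ be transverse to the line there. Then the two graphs meet only at their endpoints, at non-zero angles, and form a knot. Rotating the tori $\theta=\mathrm{const}$ shows that its isotopy class depends only on $\gamma$. The class does not change if we replace $\gamma$ by $-\gamma$, translate it by a lattice vector, or deform it through such paths.

For a triangular partition $\tau$, choose a line of negative slope that meets both positive axes and strictly separates $\tau$ from the other cells. Let $K_\tau$ be the knot of the segment of this line between the axes. The possible lines form a connected set, so $K_\tau$ is well defined. Note that $K_\emptyset$ is the unknot.

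\begin{lemma}\label{knots}
For one of the orientations of $S^3$ the following hold.
\begin{enumerate}[(i)]
\item If $z=(i,j)$ is a corner of $\tau$, there is a skein triple with $L_+=K_\tau$, $L_-=K_{\tau\setminus z}$, $\ell=ij$ and $L_\infty=K_{\tau^z}$.
\item If $\tau_{p,q}=\{(i,j):pi+qj\le pq\}$, then $K_{\tau_{p,q}}=X_{d,d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first ignore signs. For (i), take the segment of the line $x+\sigma y=i+\sigma j$ and translate it by $-z$. We get a path $f_1$ from $P_1=(-i,i/\sigma)$ to $P_2=(\sigma j,-j)$, which we let pass through $0$ at $\theta=\pi/4$. With $f_2=0$ we obtain a knot with one double point. Its two resolutions, given by moving the line slightly outwards or inwards, are $K_\tau$ and $K_{\tau\setminus z}$.

The knot runs up $f_1$ and down $f_2$. Hence the oriented smoothing separates the part with $\theta<\pi/4$ from the part with $\theta>\pi/4$. These lie in complementary solid tori and wind $i$ and $j$ times around them, so their linking number is $\pm ij$.

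The other smoothing consists of two graphs again, in which $f_1$ and $f_2$ turn back just before meeting and exchange their second halves. Their difference runs from $P_1$ almost to $0$, and then back to $-P_2$. Both points lie on one open ray from $0$, and this ray contains no lattice point since $\sigma$ is irrational. So the difference can be deformed to the segment from $P_1$ to $-P_2$. If $i>\sigma j$, translation by $(i,-j)$ takes this to the segment of $x+\sigma y=i-\sigma j$ between the axes. If $i<\sigma j$, we negate it and translate by $(-i,j)$ to get the segment of $x+\sigma y=\sigma j-i$. In both cases the knot is $K_{\tau^z}$.

For (ii), let $f_2=0$, and let $f_1$ be the segment from $(0,p)$ to $(q,0)$, pushed slightly outwards near the $d-1$ cells on it. The segment runs $d$ times along a simple closed curve $\Gamma$ of class $(b,-a)$ in the torus. Parametrize $f_1$ so that it stays close to its endpoints except when $\theta$ is close to $\pi/4$. Away from $\theta=\pi/4$ the two graphs then bound two thin discs, along which we retract them. What remains lies in a neighbourhood of $\Gamma\times\{\pi/4\}$. It is a spiral which turns $d$ times along $\Gamma$ as $\theta$ increases, closed by a descending arc that passes the $d-1$ intermediate turns on the same side. This is the closure of $\sigma_1^{\pm1}\cdots\sigma_{d-1}^{\pm1}$ in the torus framing of $\Gamma$. Its crossings have the same local form as the crossing of $K_\tau$ in (i).

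The sign of that crossing and the sign of the linking number in (i) do not depend on $\sigma$ or $z$. Orient $S^3$ so that the crossing is positive. For $\tau=\tau_{2,3}=\{(1,1)\}$, the knot $K_\tau$ is then a trefoil that is unknotted by changing a positive crossing. So it is the positive trefoil, and the skein relation for the Conway polynomial gives $\ell=+1$. Hence all the linking numbers are positive, and so are all the torus knots $\Gamma$.
\end{proof}

Combining \eqref{s1} and \eqref{s3}, we obtain for every corner $z=(i,j)$ of $\tau$
\begin{equation}\label{rec}
P(K_\tau)\le v^2P(K_{\tau\setminus z})+t^{2ij}v^{6ij}(1+tv^2)\,P(K_{\tau^z}).
\end{equation}
The passage from $K_\tau$ to $K_{\tau^z}$ is modelled on Batson's pinch move for torus knots \cite{Ba}. The following combinatorial fact controls the $\delta$-degrees in \eqref{rec}. We prove it in Section 5.

\begin{lemma}\label{G}
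There is a function $G$ on triangular partitions with $G(\emptyset)=0$ such that, for every corner $z=(i,j)$ of every $\tau$,
\[
G(\tau)=ij+G(\tau^z)\qquad\text{and}\qquad G(\tau)-G(\tau\setminus z)\in\{0,1\}.
\]
Moreover $G(\tau_{p,q})=\sum_k\lfloor m_k^2/4\rfloor$.
\end{lemma}

\subsection{The upper bound}
Let $\mu(L)$ be the least $\delta$-degree of the unreduced homology of $L$. We claim that
\[
\mu(K_\tau)\ge2G(\tau)-1 .
\]
This holds for the unknot. By induction, the two terms on the right of \eqref{rec} lie in $\delta$-degrees at least $2G(\tau\setminus z)+1$ and $2ij+2G(\tau^z)-1$. Both numbers are at least $2G(\tau)-1$ by Lemma \ref{G}.

To pass to links, keep $a$ and $b$ fixed and put $G_d=G(\tau_{da,db})$ and $G_0=0$. The squares for $(da,db)$ are those for $(a,b)$ scaled by $d$, so Lemma \ref{G} and \eqref{squares} give $G_d-G_{d-2}=(d-1)ab$. We claim that
\begin{equation}\label{mu}
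\mu(X_{d,e})\ge2G_d-d+e\qquad(e\ge0).
\end{equation}
This holds for the empty link, and for $e=d-1$ by Lemma \ref{knots}(ii). We use induction on $d$ and descending induction on $e$. Apply \eqref{s2} to Lemma \ref{cable}. The first term satisfies the required bound. For the second, $\mu(L_\infty)\ge 2G_{d-2}-(d-2)+(e-1)$, also when $e=0$. So the second term lies in $\delta$-degrees at least
\[
2(d-1)ab+1+2G_{d-2}-d+e+1=2G_d-d+e+2 .
\]
This proves \eqref{mu}.

Consider the exact sequence
\[
\khr^{i-1,j-1}\longrightarrow\khr^{i,j+1}\longrightarrow Kh^{i,j}.
\]
The first map preserves $\delta$. So a reduced class whose homological degree is least on its diagonal has non-zero image in $Kh$, in $\delta$-degree one less. By \eqref{mu}, the reduced homology of $X_{d,0}$ therefore has $\delta_{\min}\ge2G_d-d+1$.

For $\delta_{\max}$ we use the standard spanning tree bound. If a connected diagram has $n_+$ positive crossings and $s$ circles in its all-$0$ smoothing, then its reduced homology satisfies $\delta-n_+\le1-s$. Indeed, equality holds if all crossings are nugatory. Smoothing a non-nugatory crossing gives two connected diagrams, and the $1$-smoothing, which changes $s$ by one, enters with $\delta-n_+$ lowered by one. For the usual diagram of $X_{d,0}$ this gives $\delta_{\max}\le(p-1)(q-1)$. Using \eqref{squares}, we conclude that
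\[
w-1\le\frac{pq-p-q+d}{2}-G_d=\sum_k\left(\binom{m_k}{2}-\left\lfloor\frac{m_k^2}4\right\rfloor\right)=\sum_k\left\lfloor\frac{(m_k-1)^2}{4}\right\rfloor .
\]

\subsection{The lower bound}
By the universal coefficient theorem it suffices to work over $\Q$. We use two results from Floer theory.

Dowlin \cite{Do} constructs a spectral sequence from the pointed Khovanov homology of a link, with one basepoint on each component, to the knot Floer homology $\widehat{HFK}$ of its mirror image. It respects the relative $\delta$-gradings. The pointed complex has a filtration whose quotients are copies of the reduced complex, all with the same $\delta$-shift. Hence $w(\khr(L;\Q))$ is at least the width of $\widehat{HFK}(L;\Q)$.

The link $L=X_{d,0}$ is the link of the singularity $x^p=y^q$. For $\nu\in\Z_{\ge0}^d$, let $\mathsf h(\nu)$ be the codimension in $\mathbb C[[x,y]]$ of the ideal of series that vanish to order at least $\nu_i$ on the $i$th branch, for all $i$. Gorsky and N\'emethi \cite{GN1,GN2} compute the link Floer complex $CFL^-(L)$ in terms of $\mathsf h$. In their normalization the variable $U_i$ raises the $i$th coordinate of the Alexander degree $A$ by $1$ and lowers the Maslov degree $\mathsf m$ by $2$. We need the following two parts of their result.
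\begin{enumerate}[(a)]
\item The homology of the subcomplex $\{A\ge\nu\}$ is a free module of rank one over the polynomial ring in one variable $U_i$, with generator in Maslov degree $-2\mathsf h(\nu)$.
\item $HFL^-(L)$ is supported in $A\geq0$, and at $A=0$ it has rank one and Maslov degree $0$. So the same is true of $\widehat{HFL}(L)$ at $A=0$.
\end{enumerate}
The groups in question lie in even degrees, so their dimensions over $\Q$ and over $\Z/2$ agree. Write $|\cdot|$ for the sum of the coordinates. The diagonals of $\widehat{HFK}$ are the level sets of $\mathsf m+|A|$, and by (b) the diagonal $0$ is occupied.

The subcomplex in (a) has a filtration whose graded homology is spanned by the elements $U^{\mathbf n}\xi$ with $\xi\in\widehat{HFL}(L)$, $\mathbf n\in\Z_{\ge0}^d$ and $A(\xi)+\mathbf n\ge\nu$. One of them has Maslov degree $-2\mathsf h(\nu)$. For this one,
\[
\mathsf m(\xi)+|A(\xi)|\ge\bigl(2|\mathbf n|-2\mathsf h(\nu)\bigr)+\bigl(|\nu|-|\mathbf n|\bigr)\ge|\nu|-2\mathsf h(\nu).
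\]
So $w-1\ge|\nu|-2\mathsf h(\nu)$ for every $\nu$.

The successive blow-ups of $x^p=y^q$ follow the Euclidean algorithm. At the $k$th centre the curve has multiplicity $m_k$, and each branch has multiplicity $m_k/d$. Put $y_k=\lfloor(m_k-1)/2\rfloor$. Consider the series that vanish to order $y_1$ at the first centre, whose pull-back, divided by the $y_1$th power of the exceptional equation, vanishes to order $y_2$ at the second centre, and so on. These are at most $\sum y_k(y_k+1)/2$ linear conditions. They force the order on every branch to be at least $\nu_0=\sum y_km_k/d$. For $\nu=(\nu_0,\dots,\nu_0)$ we get
\[
w-1\ge|\nu|-2\mathsf h(\nu)\ge\sum_ky_k(m_k-1-y_k)=\sum_k\left\lfloor\frac{(m_k-1)^2}4\right\rfloor .
\]
This completes the proof of Theorem \ref{width}. \qed

\subsection{Relation to the stable algebras}
Stacking makes $\bigoplus_k\Hom^*(\one,F_p^k)=\bigoplus_kKh(T_{p,pk})$ a ring, the unreduced analogue of Benheddi's fusion product. The $\alpha_r$ are central in it, and by the Main Theorem it is a finite module over them. Inverting $\alpha_0$ shows that $Kh(T_{p,\infty})$ is a finite module over a polynomial ring on the $h$ elements $\alpha_r/\alpha_0$. Hogancamp \cite{Ho} proved such a statement with $p$ variables. The $(i,\delta)$-degree of $\alpha_r/\alpha_0$ is $(-2r(p-r),2r(p-r-1))$. For $p=2,3,4$ these are the degrees of the non-nilpotent classes called $x$, then $z$, then $v$ and $z^2$ in \cite{Be}.

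The conjecture of \cite{GOR} describes $Kh(T_{p,\infty})$ as the homology of a Koszul complex on even variables $x_j$ and odd variables $\xi_j$. It thus concerns the coefficient $A_0$ of our formula, while Theorem \ref{width} concerns the opposite end of the homology. The inequality \eqref{rec} links the two. Iterating it bounds $P(K_\tau)$ by a sum over the sets of cells of $\tau$ whose intervals $[\,|i-\sigma j|,\,i+\sigma j\,]$ are pairwise disjoint, with two terms for each chosen cell. When $\sigma$ is large compared with $i$, a set contains at most one such cell $(i,j)$ in each row, and its two terms have the degrees of $x_j^i$ and $x_j^{i-1}\xi_j$. A different reduction of the complex of a torus link is given in \cite{CGLS}.

\section{Loose ends: two lemmas}

\subsection{Proof of Lemma \ref{degree}}
We use the induction scheme of Sto\v{s}i\'c \cite{St2} and Ren \cite{Re}. Take $a=b=1$. Then $X_{n,e}$ is the closure of an $n$-strand braid with exponent sum $n(n-1)+e$, namely the positive full twist times the pattern. Fix a field and put
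\[
\Pi(n,e)=\sum_{i,j}\dim Kh^{i,j}(X_{n,e})\;t^iy^{u},\qquad u=j-i-n(n-2)-e .
\]
By (K1) and mirror duality, $\dim\Hom^{g_{n,r}}(\one,F_n;\F)$ is the coefficient of $t^{2r(n-r)}y^{2r}$ in $\Pi(n,0)$. For the degree $g_{n,r}+(0,2)$ we take $y^{2r-2}$ instead. The generators $\sigma_i$ are all conjugate, so the dimension of $\Hom^{g_{n,r}}(N_i,F_n;\F)=\Hom^{g_{n,r}}(\one,N_i^{-1}F_n;\F)$ is the coefficient of $t^{2r(n-r)}y^{2r}$ in $\Pi(n,-1)$.

For $n\ge2$ and $1\le e\le n-2$, Lemma \ref{cable} together with \eqref{s3} and \eqref{s1} gives
\begin{align*}
\Pi(n,0)&\le\Pi(n,-1)+t^{2n-2}(y^2+y^4)\,\Pi(n-2,0),\\
\Pi(n,-e)&\le\Pi(n,-e-1)+t^{2n-2}y^4\,\Pi(n-2,1-e),\\
\Pi(n,1)&\le\Pi(n,0)+t^{2n-1}(y^3+y^5)\,\Pi(n-2,0),\\
\Pi(n,e+1)&\le\Pi(n,e)+t^{2n-1}y^3\,\Pi(n-2,e-1).
\end{align*}
Also $\Pi(n,1-n)=\Pi(n-1,n-2)$, because both links are the positive $(n,n-1)$ torus knot. Finally $\Pi(0,0)=1$ and $\Pi(1,0)=1+y^2$.

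Iterating these relations bounds $\Pi(n,e)$ by a sum of monomials. Each is a product of some number $s$ of factors
\[
t^{2m-2}y^2,\quad t^{2m-2}y^4,\quad t^{2m-1}y^3,\quad t^{2m-1}y^5,
\]
possibly times a final $y^2$. Here $m\le n$ is the current number of strands, and it drops by at least two from one factor to the next. If $o$ of the factors are of the last two kinds, the monomial $t^iy^u$ satisfies
\begin{equation}\label{iu}
i\le2s(n-s)+o,\qquad u\ge2s+o .
\end{equation}
Call the monomial \emph{$r$-extremal} if $i\ge2r(n-r)$ and $u\le2r$. In that case $s\le r$ and $o\le2(r-s)$. If $s<r$, then $n-r-s\ge1$. Hence
\[
i\ge2s(n-s)+2(r-s)(n-r-s)\ge2s(n-s)+2(r-s)\ge2s(n-s)+o\ge i .
\]
So $o=2(r-s)$, and equality holds in both parts of \eqref{iu}. Thus $i=2r(n-r)$ and $u=2r$, the factors occur at $m=n,n-2,\dots$, and none of them involves $y^4$ or $y^5$. If $r\geq1$ we also have $s\ge1$, since $o\le s$.

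Since $u=2r$, the group in degree $g_{n,r}+(0,2)$ vanishes over every field, and hence over $\Z$. In the expansion of $\Pi(n,-1)$, every factor with $m=n$ involves $y^4$. So that expansion has no $r$-extremal monomial for $r\ge1$, which proves (ii).

For $r\ge1$, an $r$-extremal monomial for $\Pi(n,0)$ must therefore be $t^{2n-2}y^2$ times an $(r-1)$-extremal monomial for $\Pi(n-2,0)$. For $r=0$ there is just one. So $\Hom^{g_{n,r}}(\one,F_n;\F)$ has dimension at most one for every field. For $\F=\Q$ it is non-zero. This is clear for $n\le1$, and for $n\geq2$ it follows from Ren's result \cite[Corollary 2.2]{Re} that
\[
Kh^{\,2r(n-r),\;n^2+2r(n-r)-2(n-r)}(X_{n,0};\Z)\cong\Z\qquad(0\le r\le n/2).
\]
By the universal coefficient theorem, $\Hom^{g_{n,r}}(\one,F_n)\cong\Z$. \qed

\subsection{Proof of Lemma \ref{G}}
For irrational $\sigma$, define $G_\sigma$ on the initial segments of the corresponding order by $G_\sigma(\emptyset)=0$ and $G_\sigma(\tau)=ij+G_\sigma(\tau^z)$, where $z=(i,j)$ is the last cell of $\tau$. This definition is invariant under transposition, which exchanges $i$ with $j$ and $\sigma$ with $1/\sigma$.

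\medskip
\noindent\emph{Step 1: slopes close to a rational number.}
Let $a,b\ge1$ be any coprime integers. The \emph{level} of a cell is $s=ai+bj$, and its \emph{position} is $\xi=ai-bj$. Then $ij=(s^2-\xi^2)/4ab$. The congruences
\[
\xi\equiv s \pmod{2b},\qquad \xi\equiv-s\pmod{2a}
\]
determine a class $\iota(s)$ modulo $2ab$, and $\iota$ is an additive involution of $\Z/2ab$. The cells of level $s$ correspond to the integers $\xi\equiv\iota(s)$ with $|\xi|<s$.

Let $\tau(s)$ be the set of cells of level at most $s$. Take $\sigma$ slightly larger than $b/a$, close enough for all the levels under consideration. The cells are then ordered by level, and within a level by decreasing position. For a last cell $z$ of position $\xi$ we have
\begin{equation}\label{fold}
\tau^z=\tau(-\xi)\ \text{ if }\xi\le0,\qquad \tau^z=\tau(\xi-1)\ \text{ if }\xi>0 .
\end{equation}
For an integer $s\ge0$ put $\Delta(s)=s^2/4ab-G_\sigma(\tau(s))$. Let $s_0$ be the least non-negative integer congruent to one of $\pm s,\pm\iota(s)$ modulo $2ab$. We claim that
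\begin{equation}\label{Delta}
\Delta(s)=\Delta(s_0).
\end{equation}
If level $s$ has no cell, then every integer congruent to $\pm\iota(s)$ has absolute value at least $s$. This forces $s\le ab$, and hence $s=s_0$. Otherwise let $\xi$ be the position of the last cell of level $s$. If $\xi\le0$, then $\Delta(s)=\Delta(-\xi)$ by \eqref{fold}. If $\xi>0$, then $\xi-2ab\le-s$, so that $\xi<s\le2ab-\xi$. No integer congruent to $s\equiv\iota(\xi)$ then lies in $(-\xi,\xi)$. So level $\xi$ has no cell, $\tau(\xi-1)=\tau(\xi)$, and $\Delta(s)=\Delta(\xi)$. In both cases \eqref{Delta} follows by induction on $s$.

\medskip
\noindent\emph{Step 2: independence of the slope.}
Level $s_0$ has no cell, so $\tau(s_0)=\tau(s_0-1)$ if $s_0>0$. Together with \eqref{Delta}, this determines $G_\sigma(\tau(s))$ recursively. Transposition replaces $\iota$ by $-\iota$ and does not change this recursion. So we get the same values for $\sigma$ slightly smaller than $b/a$.

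Now fix $\tau$. The slopes at which $\tau$ is strictly separated from the other cells form an open interval. On a compact subinterval, $G_\sigma(\tau)$ depends on finitely many comparisons, so it can jump only at finitely many rational numbers $b/a$. At such a number $\tau=\tau(s)$ for some $s$, and we have just seen that there is no jump. Hence $G(\tau)=G_\sigma(\tau)$ is well defined, and $G(\tau)=ij+G(\tau^z)$ for every corner.

\medskip
\noindent\emph{Step 3: the increments.}
We prove that $G(\tau)-G(\tau\setminus z)\in\{0,1\}$ by induction on $|\tau|$. If $\tau$ is a single row or column, then $\tau^z=\emptyset$ and $G(\tau)=|\tau|$, so the claim holds. Assume that it is neither, and let $z=(i,j)$.

If $i,j\ge2$, the cells $(2i-1,1)$ and $(1,2j-1)$ are symmetric about $z$, so one of them lies in $\tau$. After transposing, we may therefore assume that either $i=1$, or $i,j\geq2$ and $(2i-1,1)\in\tau$. Decrease $\sigma$ until the line through $z$ first meets another cell, at $\sigma=b/a$ in lowest terms. This happens no later than the moment when the line reaches $(2,1)$ in the first case, or $(2i-1,1)$ in the second. At least one of $(i+b,j-a)$ and $(i-b,j+a)$ is a cell, and we claim that the former is. This is clear if $i=1$. In the second case $b/a\ge(i-1)/(j-1)$, so $b\le i-1$ implies $a\le j-1$.

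We are now in the situation of Step 1. The cell $(i+b,j-a)$ immediately precedes $z$, on the same level $s$. If its position is $\xi$, then that of $z$ is $\xi-2ab$. In particular $s>ab$. By \eqref{Delta}, $\Delta$ extends to an even function on $\Z$ of period $2ab$. Put
\[
J(\eta)=\frac{2\eta-1}{4ab}+\Delta(\eta-1)-\Delta(\eta).
\]
Then $J(\eta)=G(\tau(\eta))-G(\tau(\eta-1))$ for $\eta\ge1$, and
\[
J(\eta+2ab)=J(\eta)+1,\qquad J(2ab+1-\eta)=1-J(\eta).
\]
Let $E(\eta)=\Delta(\eta)$ for $\eta\le0$, and $E(\eta)=\Delta(\eta)+J(\eta)$ for $\eta>0$. By \eqref{fold}, the initial segment that ends at the cell of level $s$ and position $\eta$ has $G=s^2/4ab-E(\eta)$. Hence
\[
G(\tau)-G(\tau\setminus z)=E(\xi)-E(\xi-2ab)=
\begin{cases}0&\text{if }\xi\le0,\\ J(\xi)&\text{if }0<\xi\le2ab,\\ 1&\text{if }\xi>2ab.\end{cases}
\]
In the middle case, one of $\xi$ and $2ab+1-\xi$ is an integer $\eta$ with $1\le\eta\le ab<s$. Level $\eta$ has at most one cell, so $J(\eta)\in\{0,1\}$ by induction. Hence $J(\xi)\in\{0,1\}$.

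\medskip
\noindent\emph{Step 4: the value on $\tau_{p,q}$.}
For $n\ge0$ and irrational $\sigma>0$, put $\rho(n,\sigma)=\{(i,j):i<\sigma(n-j)\}$. We show by induction on $n$ that
\begin{equation}\label{shear}
G(\rho(n,\sigma+1))=G(\rho(n,\sigma))+\lfloor n^2/4\rfloor .
\end{equation}
If $\rho(n,\sigma)$ is empty, then $\rho(n,\sigma+1)$ is the partition $\tau(n)$ for $a=b=1$, and \eqref{Delta} gives it the value $\lfloor n^2/4\rfloor$.

Otherwise let $b/a$ be the largest fraction below $\sigma$ with denominator $a<n$. Then $\rho(n',\sigma)=\tau(n'b)$ for all $n'\le n$. Let $n_0\le a$ be the least non-negative integer congruent to $\pm n$ modulo $2a$. Since $\Delta$ is even and has period $2ab$,
\[
G(\rho(n,\sigma))=\frac ba\cdot\frac{n^2-n_0^2}{4}+G(\rho(n_0,\sigma)).
\]
The same formula holds for $\sigma+1$, with $b/a+1$ in place of $b/a$. Subtracting, and using $n_0<n$ and $n_0\equiv n\pmod 2$, we obtain \eqref{shear}.

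Finally, $\tau_{p,q}=\rho(p,\sigma)$ for $\sigma$ slightly larger than $q/p$. So \eqref{shear} gives $G(\tau_{p,p})=\lfloor p^2/4\rfloor$ and $G(\tau_{p,q+p})=G(\tau_{p,q})+\lfloor p^2/4\rfloor$. Transposition gives $G(\tau_{p,q})=G(\tau_{q,p})$. Following the Euclidean algorithm, we get $G(\tau_{p,q})=\sum_k\lfloor m_k^2/4\rfloor$. \qed

\begin{thebibliography}{CGHM}

\bibitem[AM]{AM} A. Anokhina and A. Morozov, \emph{Are Khovanov--Rozansky polynomials consistent with evolution in the space of knots?}, J. High Energy Phys. (2018).

\bibitem[BFLZ]{BFLZ} S. Baader, P. Feller, L. Lewark and R. Zentner, \emph{Khovanov width and dealternation number of positive braid links}, Math. Res. Lett. \textbf{26} (2019).

\bibitem[BGHW]{BGHW} W. Ballinger, E. Gorsky, M. Hogancamp and J. Wang, \emph{Stable deformed $\mathfrak{gl}_N$ homology of torus knots}, arXiv:2507.00175.

\bibitem[BN]{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. \textbf{9} (2005).

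\bibitem[Ba]{Ba} J. Batson, \emph{Nonorientable slice genus can be arbitrarily large}, Math. Res. Lett. \textbf{21} (2014).

\bibitem[Be]{Be} M. Benheddi, \emph{An algebra structure for the stable Khovanov homology of torus links}, arXiv:1706.08919.

\bibitem[CGHM]{CGHM} C. Caprau, N. Gonz\'alez, M. Hogancamp and M. Mazin, \emph{Khovanov--Rozansky homology of Coxeter knots and Schr\"oder polynomials for paths under any line}, arXiv:2407.18123.

\bibitem[CGLS]{CGLS} C. Caprau, N. Gonz\'alez, C. R. S. Lee and R. Sazdanovi\'c, \emph{A whittled complex for the Khovanov homology of torus links}, arXiv:2601.09079.

\bibitem[Do]{Do} N. Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:1811.07848.

\bibitem[DPP]{DPP} P. Dunin-Barkowski, A. Popolitov and S. Popolitova, \emph{Evolution for Khovanov polynomials for figure-eight-like family of knots}, arXiv:1812.00858.

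\bibitem[EH]{EH} B. Elias and M. Hogancamp, \emph{Categorical diagonalization}, arXiv:1707.04349; \emph{Categorical diagonalization of full twists}, arXiv:1801.00191.

\bibitem[GL]{GL} P. Galashin and T. Lam, \emph{Monotone links in DAHA and EHA}, arXiv:2307.16794.

\bibitem[GNR]{GNR} E. Gorsky, A. Negu\c{t} and J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology}, Adv. Math. \textbf{378} (2021).

\bibitem[GN1]{GN1} E. Gorsky and A. N\'emethi, \emph{Lattice and Heegaard Floer homologies of algebraic links}, Int. Math. Res. Not. (2015).

\bibitem[GN2]{GN2} E. Gorsky and A. N\'emethi, \emph{Links of plane curve singularities are L-space links}, Algebr. Geom. Topol. \textbf{16} (2016).

\bibitem[GOR]{GOR} E. Gorsky, A. Oblomkov and J. Rasmussen, \emph{On stable Khovanov homology of torus knots}, Exp. Math. \textbf{22} (2013).

\bibitem[Ho]{Ho} M. Hogancamp, \emph{A polynomial action on colored $\mathfrak{sl}_2$ link homology}, Quantum Topol. \textbf{10} (2019).

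\bibitem[JLPZ]{JLPZ} K. Jin, A. Lowrance, E. Polston and Y. Zheng, \emph{On the Turaev genus of torus knots}, arXiv:1703.02506.

\bibitem[Ke]{Ke} T. Kelom\"aki, \emph{Morse matchings and Khovanov homology of 4-strand torus links}, arXiv:2507.15060.

\bibitem[Kh]{Kh} M. Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. \textbf{101} (2000).

\bibitem[Me]{Me} A. Mellit, \emph{Homology of torus knots}, Geom. Topol. \textbf{26} (2022).

\bibitem[Re]{Re} Q. Ren, \emph{Lee filtration structure of torus links}, arXiv:2305.16089.

\bibitem[Ro]{Ro} L. Rozansky, \emph{A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.

\bibitem[St1]{St1} M. Sto\v{s}i\'c, \emph{Homological thickness and stability of torus knots}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem[St2]{St2} M. Sto\v{s}i\'c, \emph{Khovanov homology of torus links}, Topology Appl. \textbf{156} (2009).

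\bibitem[Tu]{Tu} P. Turner, \emph{A spectral sequence for Khovanov homology with an application to $(3,q)$-torus links}, Algebr. Geom. Topol. \textbf{8} (2008).

\end{thebibliography}

\end{document}
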